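\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\comps}{{\mathbb C}}
\newcommand{\posints}{{\mathbb N}}
\newcommand{\Tensor}{\mathbin{\hat{\otimes}}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\id}{{\operatorname{id}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\wdg}{w.dg}
\DeclareMathOperator{\wdb}{w.db}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}
\title{A Banach algebra with only flat modules is amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We show that a Banach algebra is amenable if all its left Banach modules are flat, and contractible if they are all projective. More generally, the global dimension of every Banach algebra equals its bidimension, and its weak global dimension equals its weak bidimension.
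\end{abstract}

Throughout, $A$ is a complex Banach algebra, and $A^\# := A \oplus_1 \comps$ is its unitization. All modules are Banach $A$-modules with contractive actions, regarded also as unital $A^\#$-modules, and all homomorphisms are bounded. The dual of a bimodule is a bimodule, and the dual of a right module is a left module; modules arising in this way are called {\it dual}.

For a bimodule $M$, let $C^n(A,M)$ be the space of bounded $n$-linear maps from $A^n$ to $M$, with $C^0(A,M) := M$. The {\it coboundary\/} of $t \in C^{n-1}(A,M)$ is
\begin{multline*}
 (\delta t)(a_1,\dots,a_n) := a_1.t(a_2,\dots,a_n)
 + \sum_{j=1}^{n-1} (-1)^j t(a_1,\dots,a_ja_{j+1},\dots,a_n) \\
 + (-1)^n t(a_1,\dots,a_{n-1}).a_n.
\end{multline*}
An element $c \in C^n(A,M)$ with $\delta c = 0$ is a {\it cocycle}, and $H^n(A,M)$ is the space of cocycles modulo coboundaries.

\begin{definition}
$A$ is {\it amenable\/} if $H^1(A,M) = 0$ for every dual bimodule $M$. It is {\it contractible\/} if $H^1(A,M) = 0$ for every bimodule $M$.
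\end{definition}

Amenability goes back to B.\ E.\ Johnson (\cite{Joh}). The amenable Banach algebras include the group algebras of amenable groups (\cite{Joh}) and the nuclear $C^\ast$-algebras (\cite{Haa}). They also include radical algebras, as V.\ Runde showed (\cite{Run}), and even commutative radical ones, by a theorem of C.\ J.\ Read (\cite{Rea}).

Although the definition speaks of bimodules, amenability is very often applied to representations, that is, to one-sided modules. If $E$ and $F$ are left modules, the space $\B(E,F)$ of bounded operators is a bimodule via
\[
  (a.S)x := a.(Sx) \quad\mbox{and}\quad (S.a)x := S(a.x)
  \qquad (a \in A, \, S \in \B(E,F), \, x \in E),
\]
and $H^n(A,\B(E,F))$ is isomorphic to the group $\operatorname{Ext}^n_A(E,F)$ of A.\ Ya.\ Helemskii's homology theory. The following is therefore equivalent to the usual definition (see \cite[Chapters III and VII]{Hel1}):

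\begin{definition}
A left module $E$ is {\it projective\/} if $H^1(A,\B(E,F)) = 0$ for every left module $F$. It is {\it flat\/} if this holds for every dual left module $F$.
\end{definition}

Equivalently, $E$ is flat if $E^\ast$ is injective. Since $\B(E,X^\ast) \cong (E \Tensor X)^\ast$ is a dual bimodule for each right module $X$, one obtains a basic result of the theory (\cite[Chapter VII]{Hel1}; see also \cite{CL}):

\begin{theorem} \label{classical}
If $A$ is amenable, then every left module is flat.
\end{theorem}

The converse is an old problem:

\begin{question} \label{q1}
If every left module is flat, must $A$ be amenable?
\end{question}

This is the lowest case of a question about dimensions. Given a class of bimodules, consider the least $d \in \{0,1,\dots,\infty\}$ such that $H^n(A,M) = 0$ for all $n > d$ and all $M$ in the class. This number is
\begin{itemize}
\item the {\it bidimension\/} $\db A$ for the class of all bimodules,
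\item the {\it weak bidimension\/} $\wdb A$ for the class of dual bimodules,
\item the (left) {\it global dimension\/} $\dg A$ for the class of all $\B(E,F)$, and
\item the {\it weak global dimension\/} $\wdg A$ for the class of all $\B(E,F)$ with $F$ dual.
\end{itemize}
For the equivalent definitions through projective and flat resolutions, see \cite{Hel1}, \cite{Sel}, and \cite{Pir}. Clearly, $\dg A \leq \db A$ and $\wdg A \leq \wdb A$.

\begin{question} \label{q2}
Is it always true that $\dg A = \db A$ and $\wdg A = \wdb A$?
\end{question}

Both questions come from the work of Helemskii and his school; for background, see \cite{Hel1} and the problem survey \cite{Hel2}. Affirmative answers are known for special classes. For instance, if $G$ is a locally compact group and $1 < p < \infty$, the flatness of the single module $L^p(G)$ forces $L^1(G)$ to be amenable (\cite{DDPR}, \cite{Rac}). To my knowledge, both questions have remained open in general. Their purely algebraic analogues have negative answers: every module over the field $\comps(z)$ is free, and yet $d/dz$ is a derivation which is not inner.

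We shall see that the answer to both questions is ``yes'', without any hypothesis on $A$. The reason is that the norm of a left module can be made to record a right action as well. Two ideas are borrowed. The comparison of averaged traces on consecutive blocks in Lemma \ref{l1} is the method of P.\ Enflo (\cite{Enf}) and A.\ M.\ Davie (\cite{Dav}) for the approximation problem. The self-referential sequence in the proof of Theorem \ref{main} is the simplest form of S.\ Shelah's ``black box'', which is used in algebra to prescribe endomorphism rings (see \cite{CG}). No result from these papers is needed.

We first fix some notation. For a left module $E$, let $E'$ be the Banach space of all module homomorphisms from $E$ into $A^\#$. It is a right module via $(y.a)(x) := y(x)a$. Then $E \Tensor E'$ is a bimodule, with $a.(x \otimes y).b := a.x \otimes y.b$, and
\[
  \tr \colon E \Tensor E' \to A^\#, \quad x \otimes y \mapsto y(x)
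\]
is a contractive bimodule homomorphism.

Let $M$ be a bimodule. Write $\widetilde{F} = \widetilde{F}(E,M)$ for the space of all right module homomorphisms $z \colon E' \to M$. It is a left module via $(a.z)(y) := a.z(y)$. If $M = N^\ast$ is a dual bimodule, then $\widetilde{F}$ is a weak$^\ast$-closed submodule of $\B(E',N^\ast) \cong (E' \Tensor N)^\ast$, and hence a dual left module. The formula
\[
  (\iota(\mu)x)(y) := \mu.y(x) \qquad (\mu \in M, \, x \in E, \, y \in E')
\]
defines a bimodule homomorphism $\iota \colon M \to \B(E,\widetilde{F})$. Let $F = F(E,M)$ be the closed linear span of the elements $\iota(\mu)x$. This is a submodule of $\widetilde{F}$, and $\iota$ maps $M$ into $\B(E,F)$.

Finally, $[S, x \otimes y] := (Sx)(y)$ defines a contractive bilinear map
\[
  [\,\cdot\,,\cdot\,] \colon \B(E,\widetilde{F}) \times (E \Tensor E') \to M.
\]
Checking on elementary tensors, we find that
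\begin{equation} \label{rules}
\begin{aligned}
  {[a.S,u]} &= a.[S,u], &\qquad [S.a,u] &= [S,a.u], \\
  [S,u.a] &= [S,u].a, & [\iota(\mu),u] &= \mu.\tr u.
\end{aligned}
\end{equation}

These rules let us pass from $\B(E,\widetilde{F})$ back to $M$:

\begin{proposition} \label{back}
Let $n \geq 1$, and let $c \in C^n(A,M)$ and $T \in C^{n-1}(A,\B(E,\widetilde{F}))$ satisfy $\iota \circ c = \delta T$. Let $u \in E \Tensor E'$ with $\tr u = 1$, and define $t := [T(\cdot),u] \in C^{n-1}(A,M)$. Then $\| t \| \leq \| T \| \| u \|$, and
\[
  c(a_1,\dots,a_n) = (\delta t)(a_1,\dots,a_n)
\]
for all $a_1, \dots, a_n \in A$ such that $a_n.u = u.a_n$.
\end{proposition}
\begin{proof}
The estimate is clear. Apply $[\,\cdot\,,u]$ to the equation $\iota(c(a_1,\dots,a_n)) = (\delta T)(a_1,\dots,a_n)$. By (\ref{rules}), the left side becomes $c(a_1,\dots,a_n)$, and each term of $\delta T$ but the last becomes the corresponding term of $\delta t$. Comparing the last terms, we obtain
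\[
  (c - \delta t)(a_1,\dots,a_n) = (-1)^n [T(a_1,\dots,a_{n-1}), \, a_n.u - u.a_n]. \qedhere
\]
\end{proof}

Both of our questions would thus be settled by an affirmative answer to a third:

\begin{question} \label{q3}
Are there a left module $E$ and an element $u \in E \Tensor E'$ such that $\tr u = 1$ and $a.u = u.a$ for all $a \in A$?
\end{question}

It will turn out that this is the case precisely when $A$ is separable, so that general algebras need a further argument. Everything rests on the following construction.

\begin{lemma} \label{l1}
Let $P$ be a left module, and let $\mathcal R$ be a countable set of module endomorphisms of $P$. Then there are a left module $E$ and a contractive bimodule homomorphism $\Theta \colon P \Tensor P' \to E \Tensor E'$ with the following properties:
\begin{enumerate}
\item[\rm (i)] $\tr \circ \, \Theta = \tr$.
\item[\rm (ii)] $\Theta(Rp \otimes q) = \Theta(p \otimes qR)$ for all $R \in \mathcal R$, $p \in P$, and $q \in P'$.
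\item[\rm (iii)] If a bounded sequence $(q_k)$ in $P'$ converges pointwise to $q \in P'$, then
\[
  [S,\Theta(p \otimes q_k)] \to [S,\Theta(p \otimes q)]
\]
in norm for every $p \in P$, every bimodule $M$, and every $S \in \B(E,F(E,M))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may suppose that $\mathcal R$ is non-empty and consists of contractions. Let $(R_m)_{m=1}^\infty$ be a sequence in $\mathcal R$ in which each element occurs infinitely often.

Let $W_m := \{0,1\}^m$, and let $W$ be the disjoint union of $W_1, W_2, \dots$. For $v \in W_m$ and $\beta \in \{0,1\}$, write $v\beta \in W_{m+1}$ for the concatenation. For a real number $\theta$, let
\[
  U_\theta := \left[\begin{array}{rr} \cos\theta & \sin\theta \\ -\sin\theta & \cos\theta \end{array}\right],
\]
with rows and columns indexed by $\{0,1\}$, and put
\[
  U_\theta(w,v) := \prod_{i=1}^m U_\theta(w_i,v_i) \qquad (w,v \in W_m).
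\]
For each $m$, this is an orthogonal matrix, and
\[
  \sum_{v \in W_m} U_\theta(w,v)U_{\theta'}(w',v) = U_{\theta-\theta'}(w,w').
\]
Let $\gamma := \cos(\pi/34) < 1$. If $\theta$ and $\theta'$ are distinct elements of $\{ k\pi/34 : k = 0,1,\dots,16 \}$, then both $|\cos(\theta-\theta')|$ and $|\sin(\theta-\theta')|$ are at most $\gamma$, so that
\begin{equation} \label{small}
  |U_{\theta-\theta'}(w,w')| \leq \gamma^m \qquad (w,w' \in W_m).
\end{equation}

Let $E_0$ be the space of all finitely supported functions from $W$ to $P$, on which $A$ acts pointwise. For $v \in W$ and $p \in P$, let $e_v(p) \in E_0$ take the value $p$ at $v$ and vanish elsewhere. For $q \in P'$, define
\[
  f_v(q) \colon E_0 \to A^\#, \quad x \mapsto q(x(v)).
\]

Consider the quadruples $\kappa = (m,\beta,s,l)$ with $m \geq 1$, $\beta,l \in \{0,1\}$, and $s \in \{1,-1\}$. There are sixteen possibilities for $(m \bmod 2,\beta,s,l)$. Match them with the angles $k\pi/34$, $k = 1,\dots,16$, and let $\theta$ be the angle belonging to $\kappa$. Let $R := \id_P$ if $l = 0$, and $R := R_m$ if $l = 1$. For $w \in W_m$, define
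\begin{align*}
  x_{\kappa,w}(p) &:= \sum_{v \in W_m} U_\theta(w,v) \bigl( e_v(p) + s \, e_{v\beta}(Rp) \bigr), \\
  y_{\kappa,w}(q) &:= \sum_{v \in W_m} U_\theta(w,v) \bigl( f_v(qR) - s \, f_{v\beta}(q) \bigr).
\end{align*}

Suppose that $\| p \|, \| q \| \leq 1$. From (\ref{small}) with $\theta' = 0$, we get
\begin{equation} \label{est1}
  \| f_v(q)(x_{\kappa,w}(p)) \| \leq \gamma^m \quad\mbox{and}\quad
  \| y_{\kappa,w}(q)(e_v(p)) \| \leq \gamma^m \qquad (v \in W).
\end{equation}
Let $\kappa' = (m',\beta',s',l')$ be a second quadruple, with angle $\theta'$ and operator $R'$, and let $w' \in W_{m'}$. We claim that $\zeta := y_{\kappa',w'}(q)(x_{\kappa,w}(p))$ satisfies
\begin{equation} \label{est2}
  \| \zeta \| \leq 2\gamma^{(m+m')/2}.
\end{equation}
If $|m-m'| \geq 2$, then $\zeta = 0$. If $m = m'$, then
\[
  \zeta = U_{\theta-\theta'}(w,w') \bigl( q(R'p) - ss'\delta_{\beta,\beta'} \, q(Rp) \bigr),
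\]
where $\delta_{\beta,\beta'}$ is Kronecker's symbol. For $\kappa = \kappa'$, the second factor vanishes. For $\kappa \neq \kappa'$, we have $\theta \neq \theta'$, and (\ref{small}) applies. If $m' = m+1$, write $w' = w''\beta''$ with $w'' \in W_m$. Then
\[
  \zeta = s \, U_{\theta-\theta'}(w,w'') \, U_{\theta'}(\beta'',\beta) \, q(R'Rp).
\]
If $m = m'+1$, write $w = w''\beta''$ with $w'' \in W_{m'}$. Then
\[
  \zeta = -s' \, U_{\theta-\theta'}(w'',w') \, U_{\theta}(\beta'',\beta') \, q(p).
\]
In the last two cases, $m$ and $m'$ have different parity, so that $\theta \neq \theta'$ and $\| \zeta \| \leq \gamma^{\max\{m,m'\}}$. This proves (\ref{est2}).

Let $\mathcal Y$ be the set of all maps $f_v(q)$ and $\gamma^{-m/2} y_{\kappa,w}(q)$, where $\| q \| \leq 1$ and $m$ is the first entry of $\kappa$. Define
\[
  \| x \| := \sup \{ \| y(x) \| : y \in {\mathcal Y} \} \qquad (x \in E_0).
\]
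By (\ref{est1}), we have $\| e_v(p) \| \leq \| p \|$, so this is a finite seminorm. Since $y(a.x) = ay(x)$, it satisfies $\| a.x \| \leq \| a \| \| x \|$. Let $E$ be the completion of $E_0$ modulo the elements of seminorm zero. Then $E$ is a left module, and each member of $\mathcal Y$ induces an element of the unit ball of $E'$. Together with (\ref{est1}) and (\ref{est2}), this yields
\begin{equation} \label{short}
  \| x_{\kappa,w}(p) \| \leq 2\gamma^{m/2} \| p \| \quad\mbox{and}\quad
  \| y_{\kappa,w}(q) \| \leq \gamma^{m/2} \| q \| \qquad (p \in P, \, q \in P').
\end{equation}

For each $m$, the formula
\[
  \Theta_m(p \otimes q) := 2^{-m} \sum_{v \in W_m} e_v(p) \otimes f_v(q)
\]
defines a contractive bimodule homomorphism $\Theta_m \colon P \Tensor P' \to E \Tensor E'$ with $\tr \circ \, \Theta_m = \tr$. By orthogonality, we have for each $\kappa$
\[
  \sum_{w \in W_m} x_{\kappa,w}(p) \otimes y_{\kappa,w}(q)
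  = \sum_{v \in W_m} \bigl( e_v(p) + s \, e_{v\beta}(Rp) \bigr) \otimes \bigl( f_v(qR) - s \, f_{v\beta}(q) \bigr).
\]
The angle has disappeared from the right side. Keep $m$ and $l$ fixed, and sum over $s$ and $\beta$. The mixed terms cancel, and we are left with
\[
  2^{-m-2} \sum_{\beta,s} \sum_{w \in W_m} x_{\kappa,w}(p) \otimes y_{\kappa,w}(q)
  = \Theta_m(p \otimes qR) - \Theta_{m+1}(Rp \otimes q).
\]
There are $2^{m+2}$ terms on the left. Hence, by (\ref{short}),
\begin{equation} \label{step}
  \| \Theta_m(p \otimes qR) - \Theta_{m+1}(Rp \otimes q) \| \leq 2\gamma^m \| p \| \| q \|
  \qquad (R \in \{ \id_P, R_m \}).
\end{equation}
Taking $R = \id_P$, we see that $(\Theta_m)$ converges in the operator norm. Its limit $\Theta$ is a contractive bimodule homomorphism satisfying (i). Given $R \in \mathcal R$, let $m \to \infty$ in (\ref{step}) through those $m$ for which $R_m = R$. This gives (ii).

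As $(q_k)$ is bounded and $\| \Theta - \Theta_m \| \to 0$, it suffices to prove (iii) with $\Theta_m$ in place of $\Theta$. For this, we need only show that
\[
  z(f_v(q_k)) \to z(f_v(q)) \qquad (z \in F, \, v \in W).
\]
If $z = \iota(\mu)x$ with $x \in E_0$, this says that $\mu.q_k(x(v)) \to \mu.q(x(v))$, which is true. Such elements span a dense subspace of $F$, and $(f_v(q_k))_k$ is bounded in $E'$. The convergence therefore holds for all $z \in F$.
\end{proof}

We can now answer Question \ref{q3}.

\begin{proposition} \label{sep}
The answer to Question \ref{q3} is affirmative if and only if $A$ is separable. In this case, $E$ can be chosen to be a closed submodule of $c_0(\posints,A^\#)$.
\end{proposition}
\begin{proof}
Let $(a_j)$ be a dense sequence in $A$. Apply Lemma \ref{l1} to $P := A^\#$ and the endomorphisms $p \mapsto pa_j$, and let $u := \Theta(1 \otimes \id_P)$. Then $\tr u = 1$, and
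\[
  a_j.u = \Theta(a_j \otimes \id_P) = \Theta(1 \otimes \id_P.a_j) = u.a_j \qquad (j \in \posints).
\]
By continuity, $u$ commutes with all of $A$. Each $q \in P'$ equals $\id_P.b$ with $b = q(1)$, and then $f_v(q) = f_v(\id_P).b$ and $y_{\kappa,w}(q) = y_{\kappa,w}(\id_P).b$. The norm of $E$ is thus already determined by the countably many members of $\mathcal Y$ with $q = \id_P$. All but finitely many of these vanish on any given element of $E_0$, so they embed $E$ isometrically into $c_0(\posints,A^\#)$.

Conversely, let $E$ and $u$ be as in Question \ref{q3}, and let $\epsilon > 0$. Choose $u_0 = \sum_{i=1}^r x_i \otimes y_i$ with $\| u - u_0 \| < \epsilon$. For $a$ in the unit ball of $A$, we have $\| a.u_0 - u_0.a \| < 2\epsilon$, so we may write
\[
  a.u_0 - u_0.a = \sum_{k=1}^{L(a)} x^a_k \otimes y^a_k
  \quad\mbox{with}\quad \sum_k \| x^a_k \|^2 < 2\epsilon, \quad \sum_k \| y^a_k \|^2 < 2\epsilon.
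\]
Form the tuples $X^a := (a.x_i, \, x_i, \, x^a_k)$ and $Y^a := (y_i, \, -y_i.a, \, -y^a_k)$ of length $2r + L(a)$. Their entries are bounded independently of $a$, and $\sum_k X^a_k \otimes Y^a_k = 0$. Expanding the entries of $X^a$ in terms of a maximal linearly independent subfamily, we obtain a scalar matrix $\Pi^a$ such that
\[
  X^a_k = \sum_j \Pi^a_{jk} X^a_j \quad\mbox{and}\quad \sum_k \Pi^a_{jk} Y^a_k = 0.
\]
If $L(a) = L(b)$, it follows that
\[
  a.u_0 - u_0.b - \sum_k x^a_k \otimes y^b_k = \sum_k X^a_k \otimes Y^b_k
  = \sum_{j,k} (\Pi^a_{jk} - \Pi^b_{jk}) \, X^a_j \otimes Y^b_k.
\]
Spaces of matrices are separable. We can therefore partition the unit ball of $A$ into countably many sets such that, for $a$ and $b$ in the same set, $L(a) = L(b)$ and the last sum has norm at most $\epsilon$. For such $a$ and $b$, the Cauchy--Schwarz inequality gives $\| a.u_0 - u_0.b \| \leq 3\epsilon$, and so
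\[
  \| a - b \| = \| \tr(a.u - u.b) \| \leq 5\epsilon.
\]
Since $\epsilon$ was arbitrary, $A$ is separable.
\end{proof}

For separable $A$, the rules (\ref{rules}) show that $[\,\cdot\,,u]$ is a bimodule homomorphism and a left inverse of $\iota$. Thus {\it every\/} bimodule is a direct summand of one of the form $\B(E,F)$, with $E$ fixed.

For general $A$, we replace $u$ by a family of tensors, each of which is only asked to commute with countably many elements. Let $\Lambda$ be a set with a distinguished element $0$, and let $\Omega := \Lambda^\posints$. For $\omega = (\omega_1,\omega_2,\dots) \in \Omega$ and $k \geq 0$, write
\[
  \omega|k := (\omega_1,\dots,\omega_k,0,0,\dots) \in \Omega.
\]

\begin{lemma} \label{l2}
Let $\alpha_1, \alpha_2, \dots$ be arbitrary maps from $\Omega$ into the closed unit ball of $A$. Then there are a left module $E$ and a family $(u_\omega)_{\omega \in \Omega}$ in $E \Tensor E'$ such that, for each $\omega \in \Omega$:
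\begin{enumerate}
\item[\rm (i)] $\| u_\omega \| \leq 1$ and $\tr u_\omega = 1$.
\item[\rm (ii)] $\alpha_j(\omega).u_\omega = u_\omega.\alpha_j(\omega)$ for all $j$.
\item[\rm (iii)] $[S,u_{\omega|k}] \to [S,u_\omega]$ in norm as $k \to \infty$, for every bimodule $M$ and every $S \in \B(E,F(E,M))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P := \ell^1(\Omega,A^\#)$. Let $p_\omega \in P$ take the value $1$ at $\omega$ and vanish elsewhere. For $C \subset \Omega$, define $q_C \in P'$ by $q_C(p) := \sum_{\omega \in C} p(\omega)$. Apply Lemma \ref{l1} to the endomorphisms $D_j$ and $Q_k$, for $j \geq 1$ and $k \geq 0$, given by
\[
  (D_jp)(\omega) := p(\omega)\alpha_j(\omega) \quad\mbox{and}\quad
  Q_kp := \sum_{\omega \in \Omega} p(\omega).p_{\omega|k},
\]
and let $u_\omega := \Theta(p_\omega \otimes q_{\{\omega\}})$. Then (i) is clear. Since $D_jp_\omega = \alpha_j(\omega).p_\omega$ and $q_{\{\omega\}}D_j = q_{\{\omega\}}.\alpha_j(\omega)$, assertion (ii) follows from Lemma \ref{l1}(ii).

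For (iii), let $C_k := \{ \omega' \in \Omega : \omega'|k = \omega|k \}$. Again by Lemma \ref{l1}(ii),
\[
  u_{\omega|k} = \Theta(Q_kp_\omega \otimes q_{\{\omega|k\}})
  = \Theta(p_\omega \otimes q_{\{\omega|k\}}Q_k) = \Theta(p_\omega \otimes q_{C_k}).
\]
The sets $C_k$ decrease to $\{\omega\}$, so the bounded sequence $(q_{C_k})$ converges pointwise to $q_{\{\omega\}}$. Now use Lemma \ref{l1}(iii).
\end{proof}

Our main result says that one-sided modules detect every cohomology class.

\begin{theorem} \label{main}
Let $A$ be any Banach algebra, let $M$ be a bimodule, let $n \geq 1$, and let $c \in C^n(A,M)$ be a cocycle which is not a coboundary.
\begin{enumerate}
\item[\rm (i)] There is a left module $E$ such that the class of $\iota \circ c$ in $H^n(A,\B(E,F(E,M)))$ is non-zero.
\item[\rm (ii)] If $M$ is dual, there is a left module $E$ such that the class of $\iota \circ c$ in $H^n(A,\B(E,\widetilde{F}(E,M)))$ is non-zero.
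\end{enumerate}
\end{theorem}
\begin{proof}
(i) Let $\Lambda := C^{n-1}(A,M)$. For each $t \in \Lambda$, we have $c \neq \delta t$. We may thus choose $b(t)$ in the unit ball of $A$ such that
\begin{equation} \label{bad}
  (c - \delta t)(a_1,\dots,a_{n-1},b(t)) \neq 0 \quad\mbox{for some } a_1,\dots,a_{n-1} \in A.
\end{equation}
An element $\omega \in \Omega$ is a sequence in $\Lambda$. If it converges pointwise on $A^{n-1}$, in the norm of $M$, to some $t \in \Lambda$, let $\alpha(\omega) := b(t)$. (For $n = 1$, this means convergence in $M$.) Otherwise, let $\alpha(\omega) := 0$. Let $E$ and $(u_\omega)_{\omega \in \Omega}$ be given by Lemma \ref{l2} with $\alpha_j := \alpha$ for all $j$.

Assume that $\iota \circ c = \delta T$ with $T \in C^{n-1}(A,\B(E,F))$, and put
\[
  t_\omega := [T(\cdot),u_\omega] \in \Lambda \qquad (\omega \in \Omega).
\]
Define one particular $\omega \in \Omega$ recursively by
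\[
  \omega_{k+1} := t_{(\omega_1,\dots,\omega_k,0,0,\dots)} \qquad (k \geq 0).
\]
Then $\omega_{k+1} = t_{\omega|k}$ for all $k$. By Lemma \ref{l2}(iii), the sequence $\omega$ converges pointwise to $t_\omega$, and consequently $\alpha(\omega) = b(t_\omega)$. By Lemma \ref{l2}(ii), this element commutes with $u_\omega$. Proposition \ref{back} now gives
\[
  (c - \delta t_\omega)(a_1,\dots,a_{n-1},b(t_\omega)) = 0 \qquad (a_1,\dots,a_{n-1} \in A),
\]
which contradicts (\ref{bad}).

(ii) This time, let $\Lambda$ be the closed unit ball of $A$, and apply Lemma \ref{l2} with $\alpha_j(\omega) := \omega_j$. Assume that $\iota \circ c = \delta T$ with $T \in C^{n-1}(A,\B(E,\widetilde{F}))$. For each finite set $\Phi \subset \Lambda$, choose a sequence $\omega \in \Omega$ in which all elements of $\Phi$ occur, and let $t_\Phi := [T(\cdot),u_\omega]$. By Proposition \ref{back}, we have $\| t_\Phi \| \leq \| T \|$ and
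\[
  c(a_1,\dots,a_n) = (\delta t_\Phi)(a_1,\dots,a_n) \qquad (a_1,\dots,a_{n-1} \in A, \, a_n \in \Phi).
\]
Order the sets $\Phi$ by inclusion. By the theorems of Alaoglu and Tychonoff, a subnet of $(t_\Phi)$ converges pointwise, in the weak$^\ast$ topology of $M$, to some $t \in C^{n-1}(A,M)$. Each element of $A$ acts weak$^\ast$-continuously on $M$ from either side. Hence $c = \delta t$, contrary to the hypothesis.
\end{proof}

Recall that $\widetilde{F}(E,M)$ is dual whenever $M$ is. Thus, in each degree $n \geq 1$, if the groups $H^n(A,\B(E,F))$ vanish for all left modules $E$ and $F$, then $H^n(A,M)$ vanishes for all bimodules $M$. If they vanish for all $E$ and all dual $F$, then $H^n(A,M)$ vanishes for all dual $M$. This answers Question \ref{q2}:

\begin{corollary} \label{dims}
For every Banach algebra $A$, we have
\[
  \dg A = \db A \quad\mbox{and}\quad \wdg A = \wdb A.
\]
\end{corollary}

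The bidimension does not change when $A$ is replaced by its opposite algebra. We therefore obtain a symmetry which fails for rings (\cite{Kap}):

\begin{corollary}
The left and the right global dimension of a Banach algebra coincide.
\end{corollary}

The case $n = 1$ answers Question \ref{q1} and gives the converse of Theorem \ref{classical}:

\begin{corollary}
A Banach algebra is amenable if and only if all its left Banach modules are flat. It is contractible if and only if they are all projective.
\end{corollary}

If $A$ is separable, it is enough to test the single submodule of $c_0(\posints,A^\#)$ from Proposition \ref{sep}.

For unital Banach algebras $A$ and $B$, tensoring projective resolutions gives the well-known inequality $\db(A \Tensor B) \leq \db A + \db B$ (see \cite{Hel1}). By Corollary \ref{dims}, the global dimension is subadditive as well, and the additivity problems for the two dimensions are one and the same. Our method does not decide that problem:

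\begin{question}
Is $\dg(A \Tensor B) = \dg A + \dg B$ for all non-zero unital Banach algebras $A$ and $B$?
\end{question}

\end{document}
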